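\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm,cite}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\g}{\mathbf g}
\newcommand{\m}{\mathbf m}
\newcommand{\R}{\mathbf R}
\newcommand{\M}{\mathcal M}
\newcommand{\RR}{\mathbb R}
\newcommand{\net}{\mathbb A}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\Db}{\mathbf Db}
\newcommand{\Lb}{\underline L}
\newcommand{\pr}{\partial}
\newcommand{\prs}{\partial^{\mathrm s}}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
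\newcommand{\Om}{\Omega}
\newcommand{\wt}{\widetilde}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\sn}[1]{[\![#1]\!]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\title{Global stability of Minkowski spacetime\\ with bounded $L^2$ curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known proofs of the global stability of Minkowski spacetime need at least one derivative of the curvature to be small in $L^2$. Local existence, by the theorem of Klainerman, Rodnianski and Szeftel, needs only the curvature itself. We close this gap. Smooth vacuum data that are small in a weighted $H^2\times H^1$ norm have a causally geodesically complete development, with no assumption on higher derivatives. The weights allow the metric to decay like $r^{-1/4-}$. In particular, the result holds in a neighborhood of the flat data in Bartnik's phase space, and it removes one derivative from Bieri's theorem.

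\medskip\noindent\textbf{Keywords.} Minkowski stability, bounded $L^2$ curvature, Bel--Robinson tensor, normal forms
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Einstein vacuum equations and the Cauchy problem}
We study Lorentzian $4$--manifolds $(\M,\g)$ with $\mathbf{Ric}(\g)=0$. Initial data on $\Sigma_0=\RR^3$ consist of a Riemannian metric $g$ and a symmetric $2$--tensor $k$ with
\begin{equation}\label{constraints}
R(g)=|k|^2-(\tr k)^2,\qquad \nabla^jk_{ij}=\nabla_i\tr k.
\end{equation}
Smooth data have a unique maximal globally hyperbolic development \cite{cb,cbg}. The Euclidean data $(e,0)$ give Minkowski spacetime $(\RR^{1+3},\m)$. The stability problem asks for which norms the smallness of $(g-e,k)$ forces the development to be complete. Such a norm measures both decay and regularity. This paper is mainly about regularity.

\subsection{Previous works on the stability of Minkowski spacetime}
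Global stability was first proved by Christodoulou and Klainerman \cite{CK}. Other proofs, of the global or of the exterior statement, are due to Klainerman and Nicol\`o \cite{KN}, Lindblad and Rodnianski \cite{LR}, and Hintz and Vasy \cite{HV}. Bieri \cite{Bieri} weakened both the decay and the regularity assumed in \cite{CK}. At Bieri's regularity, Shen allowed any positive rate of decay \cite{Shen23}, and then borderline decay \cite{Shen24,Shen26}. Luk, Oh and Warnick \cite{LOW} gave another proof for slowly decaying data. For the spherically symmetric Einstein--scalar field system, both thresholds were determined by Shen and Wan \cite{SW}.

The local theory reaches rougher data. After \cite{BC,Tataru}, Klainerman and Rodnianski \cite{KR} and Smith and Tataru \cite{ST} treated metrics with slightly more than two derivatives in $L^2$. In wave coordinates the endpoint $H^2$ fails \cite{EL}. It was reached in a different gauge by Klainerman, Rodnianski and Szeftel \cite{KRS}, whose bounded $L^2$ curvature theorem controls the solution for a finite time.

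\subsection{Decay and regularity in the known results}
\begin{df}
For $s\in\RR$ and $q\in\mathbb N$, we set
\[
J_{s,q}^2:=\sum_{j\le q+1}\int_{\RR^3}\jp x^{s-4+2j}|\pr^j(g-e)|^2+\sum_{j\le q}\int_{\RR^3}\jp x^{s-2+2j}|\pr^jk|^2 .
\]
\end{df}
These are the parameters of \cite{Shen23}: the metric decays like $r^{-(s-1)/2}$, and $q-1$ derivatives of the curvature are in $L^2$. Up to differences in the precise norms, stability is proved for $(s,q)=(4,3)$ in \cite{CK}, for $(2,2)$ in \cite{Bieri}, for $(s,2)$ with $s>1$ in \cite{Shen23}, and for $(1,2)$ in \cite{Shen26}. The local theorem \cite{KRS} corresponds to $q=1$. The global problem for $q=1$ is pointed out in \cite{Shen26}, where $q=\frac32$ is expected to be the limit of the method used there.

\subsection{Rough version of the main theorem}
A precise statement is given in Theorem \ref{main}.

\begin{thm}[Main Theorem, first version]\label{rough}
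For every $s>\frac32$ there is $\ep_0>0$ with the following property. If $(\RR^3,g,k)$ is a smooth vacuum initial data set and $J_{s,1}\le\ep_0$, then its maximal globally hyperbolic development is causally geodesically complete.
\end{thm}

\begin{rk}
The data need not be maximal, no higher norm is assumed finite, and neither $k$ nor the curvature need be bounded. The norm $J_{2,1}$ is that of Bartnik's phase space \cite{Bartnik}, on which the ADM mass is naturally defined. For $s<2$ the norm does not control the mass. We do not treat $1\le s\le\frac32$ or $q<1$. As in \cite{KRS}, the data are smooth, and the point is that only the rough norm enters.
\end{rk}

The proof differs from those of \cite{CK,Bieri,Shen23} in four respects.
\begin{enumerate}
\item No optical function is used. We cover spacetime by boosted boxes, whose thickness next to the light cone is $t^{1-s/3}$. When $s>\frac32$, the curvature on each rescaled box is small in $L^2$. Away from the cone, the boxes have the shape familiar from hyperboloidal foliations and from the edge-b geometry of \cite{HV2}.
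\item We use the Bel--Robinson tensor, as in \cite{CK}, but with one multiplier and no commutation. The multiplier is uniformly timelike in every box. It therefore suffices to know that the Bel--Robinson tensor is \emph{almost conserved} on a single box.
\item This almost conservation is not part of the main theorem of \cite{KRS}, and we prove the local theory independently of that work. The cubic interaction of transverse traceless waves vanishes to second order at parallel frequencies. This cancellation goes back to Weinberg \cite{Weinberg}, and it makes a normal form \cite{Shatah} bounded. The idea of combining normal forms with Strichartz estimates that lose derivatives is taken from the work of Ai, Ifrim and Tataru \cite{AIT} on minimal surfaces.
\item The boxes are placed in the spacetime by normal coordinates of a smoothed metric. These follow the true light cones accurately enough.
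\end{enumerate}

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{secpre} introduces the boxes, the multiplier and the tools we quote.
\item Section \ref{secmain} deduces the main theorem from five intermediate results.
\item Sections \ref{secboot} and \ref{secloc} contain the theory on one box.
\item Section \ref{seccurv} extends the solution and proves the curvature estimates.
\item Section \ref{secgauge} constructs the global coordinates, and Section \ref{seccomp} proves completeness.
\end{itemize}

\section{Preliminaries}\label{secpre}

\subsection{Geometric set-up}
Since $J_{s,1}$ increases with $s$, we assume $\frac32<s\le2$. We fix
\[
\beta_0:=1-\frac s3\in\Big[\frac13,\frac12\Big),\qquad \de:=\frac{1-2\beta_0}4 .
\]
For $z=(t,x)\in\RR^{1+3}$ and $r=|x|$, we define
\begin{gather*}
u=|t|-r,\qquad v=|t|+r,\qquad \ell=\jp z^{\beta_0},\\
u_*=\sqrt{u^2+\ell^2},\qquad v_*=\sqrt{v^2+\ell^2},\qquad \tau=(u+u_*)(v+v_*).
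\end{gather*}
Everything is symmetric under $t\to-t$, and we write the arguments for $t\ge0$. There $\tau$ is smooth, being even in $r$. With $c=2-u/u_*-v/v_*\in[0,2]$, we have
\begin{equation}\label{dtau}
d\log\tau=\frac{du}{u_*}+\frac{dv}{v_*}+c\beta_0\frac{u\,du+v\,dv}{2+u^2+v^2}
=c_u\frac{du}{u_*}+c_v\frac{dv}{v_*},\qquad c_u,c_v\simeq1 .
\end{equation}
Moreover $z\cdot\pr\log\tau=2-c+c\beta_0|z|^2\jp z^{-2}$. Hence the regions $\Om_T:=\{\tau<T\}$, $T>1$, are bounded, star-shaped, and exhaust $\RR^{1+3}$.

Let $n$ be the future unit normal to the level sets of $\tau$, and let $\rho:=1/n(\log\tau)$. We write $|\cdot|_z$ for the norm of tensors given by $\m+2n\otimes n$ at $z$. Let $L=\pr_t+\pr_r$ and $\Lb=\pr_t-\pr_r$, and let $e_1,e_2$ be orthonormal and tangent to the spheres. By \eqref{dtau},
\begin{equation}\label{frame}
\rho\simeq\sqrt{u_*v_*},\qquad |\cdot|_z\simeq\text{the norm in the frame }(\mathfrak bL,\ \mathfrak b^{-1}\Lb,\ e_1,\ e_2),\qquad \mathfrak b:=\sqrt{v_*/u_*}.
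\end{equation}
In particular $|z|_z\les\rho$. From now on, \emph{distances} and \emph{lengths} in $\RR^{1+3}$ refer to the line element $\rho^{-1}|dz|_z$. Along a causal curve in $\{t\ge0\}$, the increase of $\log\tau$ is comparable to the length. This remains true for any metric with $|\g-\m|_z\ll1$.

\begin{df}
The \emph{box coordinates} $y$ at $a\in\RR^{1+3}$ are given by $z=a+\rho(a)\Lambda_ay$, where $\Lambda_a$ is the boost taking $\pr_t$ to $n(a)$. In these coordinates metrics are always divided by $\rho(a)^2$. The \emph{box} of radius $r'$ is $B^{r'}_a:=\{|y|<r'\}$.
\end{df}

There is $r_0>0$ such that $u_*,v_*,\ell,\tau$ and $|\cdot|_z$ vary by bounded factors on $B_a^{r_0}$, and all $y$--derivatives of $\log\tau$ are bounded there, on each side of $t=0$. If $u_*\simeq v_*$, this follows from scaling. Otherwise, place $a$ on the positive $x^3$--axis. Then $t-x^3$, $t+x^3$ and $x'=(x^1,x^2)$ vary on the scales $u_*$, $v_*$ and $\rho$, and all $y$--derivatives of $r-x^3=|x'|^2/(r+x^3)$ are $O(u_*)$.

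We fix radii $r_0\gg r_1\gg r_2\gg r_3\gg r_4$, each sufficiently small in terms of the previous ones, and write $B_a:=B_a^{r_4}$. We fix a net $\net$ such that the boxes $B_a^{r_4/8}$, $a\in\net$, cover $\RR^{1+3}$, and each $B_a$ meets an absolutely bounded number of the others. A point is \emph{initial} if its distance to $\{t=0\}$ is at most $r_1$. Implicit constants may depend on $s$ and on the radii, except in comparisons between the radii.

\subsection{The Bel--Robinson tensor and the multiplier}
For a tensor $W$ with the symmetries of a curvature tensor, $Q[W]$ denotes the Bel--Robinson tensor of its traceless part, both taken with respect to $\m$. It is symmetric, traceless, and nonnegative on quadruples of future causal vectors. For traceless $W$ we have $Q[W](n,n,n,n)\simeq|W|_z^2$, and $Q[W]$ is divergence free if $W$ solves the flat Bianchi equations; see \cite[Chapter 7]{CK}. On $\{t\ge0\}$ we define
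\[
Z:=\pr_t+(1+v)^{-\beta_0}K,\qquad K:=\max(t,r)\,\pr_t+\min(t,r)\,\pr_r=\tfrac12(vL+|u|\Lb).
\]

\begin{lem}\label{multiplier}
In box coordinates, $Z$ is a constant multiple of a uniformly timelike, uniformly Lipschitz vectorfield, and $|Z|_z\simeq\rho/\ell$. For every $W$ we have, almost everywhere,
\[
Q[W]^{\alpha\beta\gamma\de}\pr_\alpha(Z_\beta Z_\gamma Z_\de)\ge0 .
\]
\end{lem}
\begin{proof}
The coefficients of $L$ and $\Lb$ in $Z$ are comparable to $v_*/\ell$ and $u_*/\ell$. Also $K=z\cdot\pr+\max(-u,0)\Lb$ satisfies $|\pr K|_z\les1$. With \eqref{frame}, this gives the first assertion.

The symmetrized derivative of $K$ is $\m$ for $r<t$. For $r>t$ it is $\frac tr\big(\m+\frac12(L\otimes\Lb+\Lb\otimes L)\big)$. The gradient of $(1+v)^{-\beta_0}$ is a positive multiple of $\Lb$. So the expression is a nonnegative combination of $Q(L,\Lb,Z,Z)$ and $Q(\Lb,K,Z,Z)$.
\end{proof}

The resulting weight is $\varpi:=\rho^2\ell^{-3}\tau^{-\de}$. Since $u_*\ge\ell$ and $1\le\tau\les\jp z^2$,
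\begin{equation}\label{weight}
\varpi\gtrsim\jp z^{2\de}\ \text{ everywhere},\qquad \varpi\les\jp z^{s-1}\ \text{ near }\{t=0\}.
\end{equation}

\subsection{Charts}
\begin{df}
The \emph{size} of a metric $\g$ on a subset of a box is
\[
\|\g-\m\|_{L^\infty}+\|\pr\g\|_{L^6}+\|\pr^2\g\|_{L^2},
\]
with spacetime norms in box coordinates. A \emph{chart} is a smooth map $\vp$ into $\RR^{1+3}$ whose \emph{distortion} $\|\vp-\mathrm{id}\|_{C^1}$, in box coordinates, is below a fixed small constant. The size of the chart is that of $\vp_*\g$.
\end{df}

\begin{lem}\label{transition}
Let $F$ be an isometry between two metrics of size at most $\ka\ll1$, with $|dF-I|\le\frac12$. Assume that its domain is a convex set of bounded eccentricity, or the image of one under a chart. Then there is a Poincar\'e map $P$ with
\[
\|F-P\|_{C^1}+\|\pr^2F\|_{L^6}+\|\pr^3F\|_{L^2}\les\ka .
\]
\end{lem}
\begin{proof}
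The Christoffel symbols satisfy $\pr^2F=\Gamma\cdot\pr F-(\Gamma'\circ F)(\pr F,\pr F)$. This and its derivative give the last two bounds. By Morrey's inequality $dF$ is within $O(\ka)$ of a constant matrix, and this matrix preserves $\m$ up to $O(\ka)$.
\end{proof}

We often use the following consequence. Let $\Phi,\Phi'$ map boxes into $\M$, with $\Phi'$ an embedding and both pulled-back metrics of size at most $\ka$. If $\Phi'^{-1}\Phi$ agrees with the identity to first order at one point, up to $\eta$, then it is defined and has distortion $O(\eta+\ka)$ on convex sets that contain this point and stay a fixed distance inside both boxes. To see this, dilate the convex set from the point and argue by continuity.

\begin{lem}\label{joining}
Let $U$ be a convex subset of a box, of bounded eccentricity and diameter $\gtrsim r_4$. Assume that the boxes $B_a$, $a\in\net$, which meet $U$ carry charts of size at most $\ka$ and distortion at most $\eta$, with $\ka\le\eta\ll1$. Then $U$ carries a chart of size $O(\ka)$ and distortion $O(\eta)$. On a slightly smaller set, there is such a chart $\vp$ which also satisfies
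\begin{equation}\label{improved}
\|\vp_*\g-\m\|_{H^2}\les\|\R\|_{L^2(U)}+\ka^2,
\end{equation}
where $\R$ is the curvature of $\g$.
\end{lem}
\begin{proof}
By Lemma \ref{transition}, $\vp_a\vp_b^{-1}$ is $O(\ka)$--close to a Poincar\'e map $P_{ab}$, and $P_{ab}P_{bc}=P_{ac}+O(\ka)$ on triple overlaps. The nerve of a convex cover of $U$ is simply connected. Hence $P_{ab}=P_a^{-1}P_b+O(\ka)$ with $P_a=I+O(\eta)$. The first chart is $\sum\chi_aP_a\vp_a$, where $\chi_a$ is a partition of unity built from fixed bump functions of the $\vp_a$.

In this chart, with coordinates $y$, let $H=\g-\m$. We use the regularized Poincar\'e operator $\mathcal P$ of a convex domain \cite{CM}. It maps $W^{j,p}$ to $W^{j+1,p}$ for $1<p<\infty$, and $d\mathcal P+\mathcal Pd=1$ on forms of positive degree. Put
\[
\omega_{\alpha\beta}=(\pr_\alpha H_{\beta\gamma}-\pr_\beta H_{\alpha\gamma})dy^\gamma,\qquad
\theta_\beta=(H_{\alpha\beta}+\mathcal P\omega_{\alpha\beta})dy^\alpha,\qquad 2\xi_\beta=\mathcal P\theta_\beta .
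\]
Then $\|\xi\|_{H^3\cap W^{2,6}}\les\ka$ and $\theta_\beta-2d\xi_\beta=\mathcal P(dy^\alpha\wedge\mathcal Pd\omega_{\alpha\beta})$. The form $d\omega$ is a multiple of the linearized curvature, which equals $\R+O(\ka^2)$ in $L^2$. Taking symmetric parts, $H_{\alpha\beta}-\pr_\alpha\xi_\beta-\pr_\beta\xi_\alpha$ is bounded in $H^2$ by the right side of \eqref{improved}. In the coordinates $y+\xi$, all remaining terms are quadratic. They are $O(\ka^2)$ in $H^2$ by the chain rule and H\"older's inequality.
\end{proof}

\subsection{Three quoted results}
\begin{prop}[\cite{BS,cbg}]\label{embed}
Let $D$ be a compact, spacelike, acausal disk in a maximal globally hyperbolic vacuum development $\M$. Then $D$ lies in a spacelike Cauchy hypersurface. Consequently, every globally hyperbolic vacuum development of its interior embeds isometrically in $\M$.
\end{prop}

\begin{prop}[Tataru \cite{Tataru}]\label{strichartz}
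Let $P=\pr_t^2-\mathfrak g^{i\beta}\pr_i\pr_\beta$ have coefficients uniformly close to those of the flat wave operator on $I\times\RR^3$, $|I|\le1$. Assume $\|\pr^j\mathfrak g\|_{L^1L^\infty}\le M^j$ for $j=1,2$, with $M\ge1$. If $\psi$ has spatial frequency $\simeq\la\ge1$, $p>2$ and $\frac1p+\frac1q=\frac12$, then
\[
\|\pr\psi\|_{L^pL^q}\les\la^{2/p}M^{1/p}\big(\|\pr\psi\|_{L^\infty L^2}+M^{-1}\|P\psi\|_{L^1L^2}\big).
\]
\end{prop}

Finally, we use the Weyl quantization $\Op$ on $\RR^3$, in the following rescaled form \cite[Chapter 4]{Zworski}. Let $1\le\nu\le\la$. Our symbols are supported in $|\xi|\les\la$, or are polynomials in $\xi$ that get composed with such symbols. Let $|a|_*$ be the supremum over $|\xi|\les\la$ of a fixed large number of the derivatives $(\nu^{-1}\pr_x)^i(\nu\pr_\xi)^ja$. Then $\|\Op a\|_{L^2\to L^2}\les|a|_*$. The expansion
\begin{equation}\label{weyl}
\Op a\Op b=\Op\big(ab-\tfrac i2\{a,b\}+\cdots\big),\qquad\{a,b\}=\pr_\xi a\cdot\pr_xb-\pr_xa\cdot\pr_\xi b,
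\end{equation}
cut after $l$ terms, has a remainder of norm $\les\sum_{i+j=l}|\pr_x^i\pr_\xi^ja|_*|\pr_\xi^i\pr_x^jb|_*$.

\section{Main theorem}\label{secmain}

\subsection{Statement}
From now on $(\M,\g)$ is the maximal development of smooth data with $J_{s,1}\le\ep_0$. Given a map $\iota$ into $\M$, we also write $\g$ for $\iota^*\g$.

\begin{thm}[Main Theorem, version 2]\label{main}
Let $\frac32<s\le2$ and let $\ep_0$ be small enough. Then $(\M,\g)$ is causally geodesically complete, and there is a diffeomorphism $\iota:\RR^{1+3}\to\M$ with the following properties.
\begin{enumerate}
\item We have $|\g-\m|_z\les\ep_0$. Every box $B_a$ carries a chart of distortion $O(\ep_0)$ and size $O(\ep_0\jp a^{-\de})$.
\item The curvature satisfies $\displaystyle\int_{\RR^{1+3}}\varpi\,|\R|_z^2\,dz\les\ep_0^2$.
\end{enumerate}
\end{thm}

\subsection{Main intermediate results}
The first result concerns a single box.

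\begin{thm}\label{M1}
Let $(g,k)$ be smooth vacuum data on the closed unit ball with $\|g-e\|_{H^2}+\|k\|_{H^1}\le\ka\ll1$. There is a smooth vacuum metric $\g$ on $[0,1]\times\RR^3$ which induces these data on $\{0\}\times\{|x|\le\frac12\}$ and has the following properties.
\begin{enumerate}
\item On every time slice, $\|\g-\m\|_{L^\infty}+\|\pr\g\|_{L^6}+\|\pr^2\g\|_{L^2}\les\ka$.
\item Uniformly for tensors $S$ in a bounded subset of $C_c^\infty((0,1)\times\RR^3)$,
\begin{equation}\label{almost}
\Big|\int Q[\R]^{\alpha\beta\gamma\de}\,\pr_\alpha S_{\beta\gamma\de}\,dt\,dx\Big|\les\ka^{2+\frac1{11}}.
\end{equation}
\item Along a causal geodesic, the velocity with respect to an affine parameter changes by a relative amount $O(\ka)$.
\end{enumerate}
\end{thm}

We call such a metric, after a translation and a fixed dilation, a \emph{local solution}.

For $x\in\Sigma_0$, rescale the data on the ball of center $x$ and radius $\jp x/2$ to the unit ball, and let $\ka_x$ be their norm. Summing over a set of points whose balls have bounded overlap,
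\begin{equation}\label{data}
\sum\jp x^{s-1}\ka_x^2\les\ep_0^2 .
\end{equation}
Apply Theorem \ref{M1} towards the past, and then towards the future from a slightly earlier slice. By Proposition \ref{embed} we obtain embeddings $\Phi^0_x:B^{r_0}_{(0,x)}\to\M$, which pull $\g$ back to restrictions of local solutions of size $O(\ka_x)$. By Lemma \ref{transition}, $(\Phi^0_x)^{-1}$ maps $x'\in\Sigma_0$ to $(0,x')$ up to $O(\ka_x)$ in $C^1$. The transition maps between these embeddings have distortion $O(\ep_0\jp x^{-\de})$.

\begin{df}
A smooth local diffeomorphism $\iota:\Om_T\to\M$ is \emph{$(T,\eta)$--admissible} if:
\begin{enumerate}
\item $|\g-\m|_z\le\eta$;
\item every box $B_a\subset\Om_T$ carries a chart of size and distortion at most $\eta$;
\item if moreover $a=(t,x)$ is initial, then $(\Phi^0_x)^{-1}\iota$ has distortion at most $\eta$ on $B_a$.
\end{enumerate}
\end{df}

Fix $T_0>1$ such that $\Om_{T_0}\subset B_0^{r_1}$; the radius $r_2$ is chosen after $T_0$. Then $\Phi^0_0$ is $(T_0,C\ep_0)$--admissible. In the next two theorems $T\ge T_0$ and $\ep_0\le\eta\ll1$.

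\begin{thm}\label{M2}
If $\iota$ is $(T,\eta)$--admissible, there is a $(1000\,T,C\eta)$--admissible map which equals $\iota$ at the points of $\Om_T$ whose distance to $\pr\Om_T$ is at least $r_2$.
\end{thm}

\begin{thm}\label{M3}
If $\iota$ is $(T,\eta)$--admissible, then every box $B_a\subset\Om_{T/2}$ carries a chart of distortion $O(\eta)$ and size $O(\ep_0\jp a^{-\de})$, and $\int_{\Om_{T/2}}\varpi|\R|_z^2\,dz\les\ep_0^2$.
\end{thm}

Theorem \ref{M3} improves the size of the charts but not their distortion. The distortion is improved by a change of coordinates, which uses an auxiliary smooth metric. Let $A_0\le A_1\le A_2$ be constants.

\begin{df}
The statement $\mathbf H(T)$ asserts that there are a $(T,A_2\ep_0)$--admissible map $\iota$ and a smooth Lorentzian metric $\wt\g$ on $\Om_T$ such that:
\begin{enumerate}
\item Near the origin, $\iota=\Phi^0_0$ and $\wt\g=\m$. The coordinates $z$ are normal coordinates of $\wt\g$, and the radially parallel coframe $\mathbf e$ satisfies $|\mathbf e-dz|_z\le A_2\ep_0$.
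\item Every $B_a\subset\Om_T$ carries charts $\vp_a,\wt\vp_a$ of distortion at most $A_2\ep_0$ with
\begin{equation}\label{pair}
\operatorname{size}(\vp_a)+\|\wt\vp_{a*}\wt\g-\m\|_{C^2}+\|\vp_a-\wt\vp_a\|_{C^1}\le A\,\ep_0\jp a^{-\de},
\end{equation}
where $A=A_0$ if $\tau(a)\ge T/32$, and $A=A_1$ otherwise.
\end{enumerate}
\end{df}

\begin{thm}\label{M4}
If $A_0,A_1,A_2,\ep_0^{-1}$ are chosen large enough, in this order, then $\mathbf H(T)$ implies $\mathbf H(32T)$ for all $T\ge1000\,T_0$. The map $\iota$ is unchanged on $\Om_{T/32}$.
\end{thm}

\begin{thm}\label{M5}
If $\iota:\RR^{1+3}\to\M$ is $(T,\eta)$--admissible for all $T$, with $\ep_0\le\eta\ll1$, then $(\RR^{1+3},\g)$ is causally geodesically complete.
\end{thm}

\subsection{Proof of the main theorem}
Apply Theorem \ref{M2} to $\Phi^0_0$, and take $\wt\g=\m$ and $\wt\vp_a=\mathrm{id}$. This gives $\mathbf H(1000\,T_0)$. We iterate Theorem \ref{M4}. The maps stabilize on compact sets, so we obtain $\iota:\RR^{1+3}\to\M$ which is $(T,A_2\ep_0)$--admissible for all $T$. Theorem \ref{M3} gives properties 1 and 2, and Theorem \ref{M5} gives completeness. By Lemma \ref{convex} below, $\iota$ is an embedding whose image contains $\Sigma_0$. Every point of $\M$ lies on a timelike geodesic that meets $\Sigma_0$, so $\iota$ is onto. This proves Theorems \ref{main} and \ref{rough}.

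\section{Local bootstrap assumptions and first consequences}\label{secboot}
Sections \ref{secboot} and \ref{secloc} prove Theorem \ref{M1}. Their notation is independent of the global set-up. We write $\|\cdot\|_p$ for the norm of $L^p(\RR^3)$, and $(\prs Y)_{ij}=\pr_iY_j+\pr_jY_i$.

\subsection{Extension of the data}
\begin{lem}
The restriction of the data to $\{|x|\le\frac12\}$ extends to a solution of \eqref{constraints} on $\RR^3$ such that $h:=g-e\in L^6$, $\|(\pr h,k)\|_{H^1}\les\ka$, and $(\pr h,k)\in H^j$ for all $j$.
\end{lem}
\begin{proof}
We use the conic solution operators of Mao and Tao \cite{MT}. Write the constraints as $\mathcal D+\mathcal Q=0$, where the linear part is $\mathcal D=\big(\pr_i\pr_j(h-e\tr h)^{ij},\ \pr_i(k-e\tr k)^{ij}\big)$. Let $\chi\in C^\infty(\mathbb S^2)$ have integral $1$ and be supported in a hemisphere. Set $K^i=\chi(x/|x|)x^i|x|^{-3}$ and $K^{ij}=x^iK^j$. Then $\pr_iK^i$ is the Dirac mass and $\pr_jK^{ij}=K^i$. So a right inverse $\mathcal S$ of $\mathcal D$ is given by
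\[
(h-e\tr h)^{ij}=K^{ij}*f,\qquad (k-e\tr k)^{ij}=K^i*f^j+K^j*f^i-\pr_lK^{ij}*f^l .
\]
It preserves support in half-spaces that point towards the hemisphere. It is bounded from $\dot H^{-1}\cap L^2$ to the norm $\|(\pr h,k)\|_{H^1}$. The terms of $\mathcal Q$ have the form $\pr(O(h)\pr h)$, $\pr(O(h)k)$ or $O(|\pr h|^2+|k|^2)$, so $\mathcal Q$ is a smooth map in the opposite direction that vanishes to second order.

Extend the data to a smooth, compactly supported pair $U_0$ of norm $O(\ka)$. Its error $f_0=(\mathcal D+\mathcal Q)U_0$ is supported in $|x|\ge1$. Split $f_0=f_1+\dots+f_6$ smoothly, with supports in the six half-spaces $\{\pm x^i\ge\frac12\}$. Define successively $U_j=U_{j-1}+\mathcal S_jf$, where $f$ solves
\[
f=-f_j-\mathcal Q(U_{j-1}+\mathcal S_jf)+\mathcal Q(U_{j-1})
\]
by contraction among functions supported in the $j$-th half-space. Then $U_6$ solves the constraints. Difference quotients in the last equation give the higher regularity.
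\end{proof}

\subsection{The gauge}
Write $\g=-N^2dt^2+g_{ij}(dx^i+X^idt)(dx^j+X^jdt)$, and set
\begin{gather*}
\pr_0=\pr_t-X^i\pr_i,\qquad A^{ij}=N^2g^{ij},\qquad h=g-e,\qquad\pi=\pr_0h,\qquad b^\alpha=\g^{0\alpha}-\m^{0\alpha},\\
w=(h,b),\qquad\Db=(\pr b,|D|b),\qquad V=(\pr w,\pi,|D|b).
\end{gather*}
Here $\pr$ includes $\pr_t$, and $|D|=\sqrt{-\Delta}$. Note that $N$ and $X$ are functions of $b$ alone. The letter $F$ stands for a smooth function. In equations, $O(\Db)$, $O(VV)$ and so on denote multilinear expressions with coefficients $F(w)$.

We use a damped wave gauge, in the spirit of \cite{LS}, with a damping rate proportional to the frequency:
\begin{equation}\label{gauge}
\boldsymbol\Gamma^0=|D|b^0,\qquad\boldsymbol\Gamma^i=2|D|b^i,\qquad\text{where }\boldsymbol\Gamma^\alpha:=-\Box_\g x^\alpha .
\end{equation}
Since $2\mathbf{Ric}^{\alpha\beta}=\g^{\gamma\de}\pr_\gamma\pr_\de\g^{\alpha\beta}+\g^{\alpha\gamma}\pr_\gamma\boldsymbol\Gamma^\beta+\g^{\beta\gamma}\pr_\gamma\boldsymbol\Gamma^\alpha+O(VV)$, the reduced equations are
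\begin{gather}
\g^{\alpha\beta}\pr_\alpha\pr_\beta h=O(\pr|D|b)+O(VV),\label{redh}\\
(\pr_t+|D|)^2b^0=f^0,\qquad(\pr_t+|D|)^2b^i-\pr_i|D|b^0=f^i.\label{redb}
\end{gather}
Here $f$ is a sum of $O(VV)$ and of terms $F(w)(\pr_x,|D|)\Db$ with $F(0)=0$. At $t=0$ we take $b=0$ and determine $\pr_tb$ from \eqref{gauge}.

The usual iteration solves this system for a short time. It uses the energy inequality for \eqref{redh} and the smoothing estimate \eqref{duhamel} below for \eqref{redb}. It also shows that the solution continues, with $V\in C_tH^j$ for all $j$, as long as $\|V\|_{H^1}$ is small and $\|V\|_{H^2}$ is bounded. The difference of the two sides of \eqref{gauge} solves a homogeneous wave equation by the Bianchi identity, and it has zero data by \eqref{constraints}. So \eqref{gauge} holds and $\g$ is vacuum.

\begin{lem}
Let $\Gamma_{iac}=\frac12(\pr_ah_{ic}+\pr_ch_{ia}-\pr_ih_{ac})$. Then
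\begin{gather}
g^{ij}\pi_{ij}=O(\Db),\qquad g^{ac}\Gamma_{iac}=O(\Db),\label{con1}\\
\pr_a(g^{ac}g^{ij}\pr_ch_{ij}),\ \ \pr_a(g^{ac}\pi_{ci})=\pr_xO(\Db)+O(VV),\label{con2}\\
\pr_0\pi-\pr_a(A^{ac}\pr_ch)=\NN+\prs Y+O(\Db\,V),\qquad Y=O(\Db),\label{wave}
\end{gather}
where
\begin{equation}\label{N}
\NN_{ij}=g^{ac}\pi_{ia}\pi_{cj}-2A^{al}g^{cd}(\pr_ah_{ci}\pr_lh_{dj}-\Gamma_{iac}\Gamma_{jld})+A^{ac}g^{ld}\pr_ah_{cd}\pr_lh_{ij}.
\end{equation}
\end{lem}
\begin{proof}
The volume density of $\g$ is $N\sqrt{\det g}$. Hence, up to $O(\pr b)$, we have $\boldsymbol\Gamma^0=\frac12N^{-2}g^{ij}\pi_{ij}$ and $\boldsymbol\Gamma^i=g^{ij}g^{ac}\Gamma_{jac}-X^i\boldsymbol\Gamma^0$. This gives \eqref{con1}. Next, we have
\begin{align*}
\pi_{ij}&=-2Nk_{ij}+g_{aj}\pr_iX^a+g_{ia}\pr_jX^a,\\
\pr_0k_{ij}&=N(\Ric_{ij}-2k_{ia}k^a_j+k_{ij}\tr k)-\nabla_i\nabla_jN+O(\Db\,V),\\
\Ric_{ij}&=-\tfrac12g^{ac}\pr_a\pr_ch_{ij}+\tfrac12\prs(g^{ac}\Gamma_{\cdot ac})_{ij}+g^{al}g^{cd}(\pr_ah_{ci}\pr_lh_{dj}-\Gamma_{iac}\Gamma_{jld})+O(\Db\,V).
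\end{align*}
Inserting the first and third lines in \eqref{constraints} gives \eqref{con2}. Applying $\pr_0$ to the first line gives \eqref{wave}.
\end{proof}

\subsection{Bootstrap assumptions}
The frequencies $\la,\mu,\nu\ge1$ are dyadic, and $f_\la=P_\la f$ are the inhomogeneous Littlewood--Paley pieces. We fix $\si:=0.77$. On a time interval $[0,t_*]\subset[0,1]$ we define
\[
c_\la:=\sum_\mu\min\big((\mu/\la)^3,(\mu/\la)^{0.9}\big)\|V_\mu\|_{L^\infty L^2},\qquad B(t):=\ka+\sup_\mu\mu^{\si-1}\|V_\mu(t)\|_\infty .
\]
For $j=1,2$ we have $\sum\la^{2j}c_\la^2\simeq\sum\la^{2j}\|V_\la\|_{L^\infty L^2}^2$. With $\ep$ a large fixed multiple of $\ka$, we assume
\begin{equation}\label{boot}
\sum_\la\la^2c_\la^2\le\ep^2,\qquad\|B\|_{L^2}\le\ep .
\end{equation}
Let $c^0_\la$ be the analog of $c_\la$ at $t=0$, and let $d_\la:=c_\la^0+\ep c_\la\les c_\la$.

\begin{lem}\label{products}
At each time, for $\nu\le\la$,
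\begin{gather}
\|P_\la(F(w)V)\|_2\les c_\la,\qquad\|P_\la(F(w)V)\|_\infty\les B\la^{1-\si},\qquad\|P_\la(F(w)VV)\|_2\les B\la^{1-\si}c_\la,\label{P1}\\
\|P_\la(F(w)V)-F(w_{\le\nu})V_\la\|_2+\la\|P_\la F(w)-F'(w_{\le\nu})w_\la\|_2\les B\nu^{-\si}c_\la\quad(\la\ge2).\label{P2}
\end{gather}
If $F(0)=0$, the first two bounds gain a factor $\ep$.
\end{lem}
\begin{proof}
Write $F(w)=F(w_1)+\sum_{\mu\ge2}w_\mu\int_0^1F'(w_{\le\mu/2}+\theta w_\mu)d\theta$. The $\mu$-th coefficient has $j$-th derivatives $O(\mu^j)$. For $\la\ge2$, this gives the usual bounds
\[
\|P_\la F(w)\|_2\les\la^{-1}c_\la,\qquad\|P_\la F(w)\|_\infty\les\min(\ep\la^{-1/2},B\la^{-\si}).
\]
Now split each product into low--high, high--low and high--high parts, and put a factor of highest frequency in $L^2$. The high--high sums converge since $1-\si<\frac12$. In the low--high part of the first term of \eqref{P2}, the commutator with $P_\la$ is $O(B\la^{-\si}c_\la)$, and $\|P_{\le\la/8}F(w)-F(w_{\le\nu})\|_\infty\les B\nu^{-\si}$. The bound for the second term of \eqref{P2} follows from the first, applied to $\pr_xF(w)=F'(w)\pr_xw$.
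\end{proof}

\subsection{Estimates for the lapse and the shift}
\begin{lem}\label{lapse}
We have $\|(\Db)_\la\|_{L^\infty L^2}\les d_\la$. Every $Y=O(\Db)$ satisfies
\begin{equation}\label{Y}
\|Y_\la\|_{L^1L^2}\les\la^{-\si}d_\la,\qquad\|Y_\la\|_{L^2L^2}\les\la^{-1/2}d_\la,\qquad\|Y_\la\|_{L^1L^\infty}\les\ep\la^{1/2-\si}.
\end{equation}
On $[t_0,t_*]$, we may replace $d_\la$ by $(\ep+e^{-t_0\la/4})c_\la$.
\end{lem}
\begin{proof}
Duhamel's formula for \eqref{redb} gives
\begin{equation}\label{duhamel}
\|(\Db)_\la(t)\|_2\les e^{-t\la/4}c^0_\la+\int_0^te^{-(t-t')\la/4}\|f_\la(t')\|_2\,dt' .
\end{equation}
Let $x_\la=\|(\Db)_\la\|_{L^pL^2}$ with $p=1$ or $2$. We split products as above, and use Bernstein's inequality from $L^1$ to $L^2$ for the high--high part of $F(w)(\pr_x,|D|)\Db$. We find
\[
x_\la\les\la^{-1/p}c^0_\la+\la^{-1}\|f_\la\|_{L^pL^2}\les\la^{-1/p}c^0_\la+\ep\la^{-\si}c_\la+\ep\sum_{\mu\ge\la/8}\frac\la\mu x_\mu .
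\]
Divide by the claimed bound and take the supremum over $\la$, which is finite by smoothness. The last term is absorbed. This proves the first two bounds of \eqref{Y} for $\Db$, and \eqref{P2} extends them to $Y$. The third follows from Bernstein's inequality. The other assertions follow by inserting the resulting bound for $f_\la$ in \eqref{duhamel}.
\end{proof}

\subsection{The metric as a sum of transverse traceless waves}
Let $G=w_{\le\nu}$ be a truncation of $w$. In the following operators, $g,N,X,A$ are evaluated at $G$. For a pair $U=(U^1,U^2)$ of symmetric tensors of frequency $\simeq\mu$, we set
\[
\LL U:=\pr_0U-\cA(G,D)U,\qquad\cA(G,\xi):=\begin{pmatrix}0&\mu\\-\vr^2/\mu&0\end{pmatrix},\qquad\vr^2:=A^{ij}\xi_i\xi_j,
\]
and $\CC U:=(g^{ij}U^l_{ij},\ \mu^{-1}g^{ac}\pr_aU^l_{ci})_{l=1,2}$. Thus $\LL U=0$ is the wave equation, and $\CC U=0$ says that $U$ is transverse and traceless.

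\begin{lem}\label{waves}
Let $\mu\ge2$, $\nu'=\min(\mu,\nu)$ and $U_\mu:=(\mu h_\mu,\pi_\mu)$. Then
\begin{gather}
\|\LL U_\mu-(0,\prs Y_\mu)\|_2\les B\mu\,\nu'^{-\si}c_\mu,\label{W1}\\
\|\CC U_\mu\|_{L^1L^2}\les\nu'^{-\si}c_\mu,\qquad\|\CC U_\mu\|_{L^2L^2}\les\mu^{-1/2}d_\mu+\ep\nu'^{-\si}c_\mu,\label{W2}\\
\|\CC U_\mu\|_{L^1L^\infty}+\mu^{-1}\|\LL U_\mu\|_{L^1L^\infty}\les\ep\mu\,\nu'^{-\si-1/2}.\label{W3}
\end{gather}
Moreover $\|\pr^2w_\mu\|_\infty+\|\pr\pi_\mu\|_\infty\les B\mu^{2-\si}$, and
\begin{equation}\label{W4}
\|\pr^jG\|_\infty\les B\nu^{j-\si}\quad(j=1,2),\qquad\|\pr b_{\le\nu}\|_{L^1L^\infty}+\|g^{ac}(G)\pr_ah_{\le\nu,ci}\|_{L^1L^\infty}\les\ep .
\end{equation}
\end{lem}
\begin{proof}
We first replace each coefficient $F(G)$ by $P_{\le\mu/8}F(w)$, so that all expressions have frequency $\simeq\mu$. Apply $P_\mu$ to $\pr_0h=\pi$ and to \eqref{con1}--\eqref{wave}, after writing $X\cdot\pr\pi$ in divergence form. Lemmas \ref{products} and \ref{lapse} give \eqref{W1} and \eqref{W2} with $\nu'=\mu$. For the trace of $h_\mu$, we use the first equation of \eqref{con2} and the ellipticity of $g^{ac}\pr_a\pr_c$. The divergence of $h_\mu$ then follows from \eqref{con1}. Bernstein's inequality gives \eqref{W3}.

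Returning to $F(G)$ changes the coefficients by $O(B\nu'^{-\si})$ in $L^\infty$. All three estimates allow this.

By \eqref{redh} and \eqref{redb}, $\pr_t^2w=\pr_xO(V)+O(VV)$, where a Riesz transform may act on a factor $V$. The bounds for the second derivatives follow from \eqref{P1}, with Bernstein's inequality for the quadratic term. The last bound in \eqref{W4} follows by summing \eqref{Y} and \eqref{W3} over $\mu\le\nu$.
\end{proof}

\subsection{Strichartz estimates}
\begin{lem}\label{Bbound}
We have $\|B\|_{L^2}\les\ka+\sup_\la\la c_\la$.
\end{lem}
\begin{proof}
Let $\nu\simeq\la^{2/(2+\si)}$ and $M\simeq\la^{(2-\si)/(2+\si)}$, so that $\nu^{2-\si}\simeq M^2$ and $\la\nu^{-\si}\simeq M$. Let $P$ be the principal part of \eqref{redh}, divided by $\g^{00}$ and evaluated at $w_{\le\nu}$. By \eqref{W4}, Proposition \ref{strichartz} applies. Writing \eqref{redh} in divergence form, Lemmas \ref{products} and \ref{lapse} give $\|Ph_\la\|_{L^1L^2}\les Mc_\la$. We have $M^{1/2}\les\la^{0.223}$. Taking $p$ close to $2$ and using Bernstein's inequality,
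\[
\|\pr h_\la\|_{L^2L^\infty}\les\la^{1.225}c_\la .
\]
By \eqref{Y}, $\|(\Db)_\la\|_{L^2L^\infty}\les\la c_\la$. By \eqref{P1}, $\|\pi_\la-\pr_th_\la\|_\infty\les\ep B\la^{1-\si}$. Since $0.225<1-\si$, we can sum over $\la$.
\end{proof}

\section{Energy estimates on a box (Theorem \ref{M1})}\label{secloc}

\subsection{The null structure}
\begin{lem}\label{null}
Let $\xi_1,\xi_2,\xi_3$ be unit vectors in a Euclidean $3$--space which agree up to signs and $O(\vt)$. Let $E_j$ be bounded, symmetric, traceless tensors with $E_j\xi_j=0$. Every complete contraction of $E_1\otimes E_2\otimes E_3$, alone or with two of the $\xi_j$, is $O(\vt^2)$.
\end{lem}
\begin{proof}
We have $E_j\xi_l=O(\vt)$ and $E_j(\xi_l,\xi_{l'})=O(\vt^2)$. This covers all contractions in which the vectors meet the tensors. Since the traces vanish, only $\tr(E_1E_2E_3)$ remains. Write $E_j=E_j'+\xi_1\otimes v_j+v_j\otimes\xi_1+O(\vt^2)$, where $v_j=O(\vt)$ and $E_j'$ is traceless on the plane $\xi_1^\perp$. The terms linear in the $v_j$ vanish. The product of three traceless symmetric $2\times2$ matrices has trace zero.
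\end{proof}

Let $U_1,U_2,U_3$ be pairs of symmetric tensors with frequencies $\la_1\les\la_2\simeq\la_3$. A \emph{cubic form} $I(t)$ is the integral over $\RR^3$ of $F(G)$ times a complete $g(G)$--contraction of one entry of each $U_j$. The contraction contains either no derivative or two spatial derivatives, each divided by the frequency of the factor on which it falls.

\begin{prop}\label{trilinear}
Assume $\LL U_j=\prs Y_j+R_j$. Using the $L^\infty$ norm for $j=1$ and the $L^2$ norm for $j=2,3$, set
\[
n_j=\|U_j\|+\|Y_j\|,\qquad e_j=\|\CC U_j\|+\la_1^{-1}\|R_j\| .
\]
Then, on any time interval and for $0<\theta<\frac12$,
\begin{multline*}
\Big|\int I\,dt\Big|\les|\log\theta|\bigg(\frac{\sup n_1n_2n_3}{\la_1}+\int\Big(\theta^2+\frac{\|\pr G\|_\infty}{\theta\la_1}\Big)n_1n_2n_3\,dt\\
+\int(e_1n_2n_3+n_1e_2n_3+n_1n_2e_3)\,dt\bigg).
\end{multline*}
\end{prop}
\begin{proof}
For a symbol $m(G,\xi_1,\xi_2)$ with values in trilinear forms, let
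\[
I_m=\int e^{ix(\xi_1+\xi_2)}\,m(G(x),\xi_1,\xi_2)\big[\widehat U_1(\xi_1),\widehat U_2(\xi_2),U_3(x)\big]\,d\xi_1d\xi_2dx .
\]
Put $\xi_3=-\xi_1-\xi_2$, and let $\vt$ be the sine of the $g(G)$--angle between $\xi_1$ and $\xi_2$. We call $m$ \emph{regular} if it is supported in $|\xi_j|\simeq\la_j$ and has bounded derivatives in $(G,\xi_1/\la_1,\xi_2/\la_2)$. Our form equals $I_m$ for a regular $m$, up to $O(\la_3^{-1}\|\pr G\|_\infty n_1n_2n_3)$.

\emph{Step 1: multiplier bounds.} Let $m'$ be regular and $O(\vt^2)$, and let $m''=m'/(\vt^2+\theta^2)$. We claim that
\begin{equation}\label{mult}
|I_{m''}|\les|\log\theta|\,\|U_1\|_\infty\|U_2\|_2\|U_3\|_2 .
\end{equation}
We also claim that moving a Lipschitz factor $F$ from $U_j$ to $U_3$, for $j=1,2$, changes $I_{m''}$ by at most $(\theta\la_j)^{-1}\|\pr_xF\|_\infty$ times this bound. For regular symbols both claims are clear, since their kernels decay rapidly.

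Split $m''$ dyadically according to the Euclidean angle $\vt_0\ge\theta$ between the lines through $\xi_1$ and $\xi_2$. Then split it into caps of size $\vt_0$ for the direction of $\xi_2$. On a cap, use the variables $\xi_j=\la_j(\xi_j^\parallel,\vt_0\xi_j^\perp)$. By Taylor's formula, $m'/\vt_0^2$ and $(\vt^2+\theta^2)/\vt_0^2\simeq1$ have bounded derivatives in these variables and in $G$. A Fourier series in $G$ reduces the claims to symbols independent of $G$. Each piece then has a kernel bounded in $L^1$. It sees only the parts of $U_2$ and $U_3$ with frequencies in a double cone of aperture $O(\vt_0)$. Cauchy--Schwarz over the caps, and summation over $\vt_0$, give \eqref{mult}.

The same bound holds for all derivatives $(\theta\la_j\pr_{\xi_j})^lm''$. Decompose $U_j$ and $U_3$ along cubes of side $(\theta\la_j)^{-1}$. The pairs of cubes with a given offset $l\in\mathbb Z^3$ then contribute $O(\jp l^{-10})$ times \eqref{mult}; to sum over these pairs, insert the same random signs in $U_j$ and $U_3$. On such a pair, $F$ is constant up to $O(\jp l(\theta\la_j)^{-1}\|\pr_xF\|_\infty)$. This proves the second claim.

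\emph{Step 2: algebra.} Let $\Pi(G,\xi)$ be the orthogonal projection onto transverse traceless tensors. The symbol of $\CC$ has constant rank, so $1-\Pi$ is a smooth left multiple of it. Hence
\[
m=m^{\mathrm{TT}}+\sum_jm_j\circ\CC_j,
\]
where the $m_j$ are regular, the index $j$ refers to the argument, and $m^{\mathrm{TT}}$ is $m$ composed with $\Pi(G,\xi_j)$ in each argument. By Lemma \ref{null}, $m^{\mathrm{TT}}=O(\vt^2)$.

The matrix $\cA(G,\xi_j)$ has eigenvalues $\pm i\vr_j$. Decompose $m^{\mathrm{TT}}=\sum m_\pm$ according to the eigenspaces in the three arguments. On each of them, $\cA_1+\cA_2+\cA_3$ acts by $i\Phi$ with $\Phi=\pm\vr_1\pm\vr_2\pm\vr_3$. Heron's formula reads
\[
(\vr_1+\vr_2+\vr_3)(-\vr_1+\vr_2+\vr_3)(\vr_1-\vr_2+\vr_3)(\vr_1+\vr_2-\vr_3)=4\vr_1^2\vr_2^2\vt^2 .
\]
Two of the factors are $O(\la_2)$ and two are $O(\la_1)$. So $\vt^2=\Phi\Phi'$, where $\la_1\Phi'$ has the bounds of a regular symbol. We obtain
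\[
m^{\mathrm{TT}}=\mathfrak n\circ(\cA_1+\cA_2+\cA_3)+\frac{\theta^2m^{\mathrm{TT}}}{\vt^2+\theta^2},\qquad\mathfrak n:=\sum\frac{\Phi'm_\pm}{i(\vt^2+\theta^2)} .
\]

\emph{Step 3: integration by parts.} Step 1 applies to $\la_1\mathfrak n$. Differentiate $I_{\mathfrak n}$ in time, insert $\pr_tU_j=X\cdot\pr U_j+\cA U_j+\prs Y_j+R_j$, and move the coefficients of $X$ and $\cA$ to the third argument. The terms with $X$ cancel because $\xi_1+\xi_2+\xi_3=0$. The terms $\prs Y_j$ vanish because $\Pi(G,\xi)$ annihilates $\xi\otimes Y+Y\otimes\xi$ for every $G$; for $j=3$ this requires one integration by parts. Every error made so far is $O(|\log\theta|(\theta\la_1)^{-1}\|\pr G\|_\infty n_1n_2n_3)$. What remains is $I_{\mathfrak n\circ(\cA_1+\cA_2+\cA_3)}$ and the terms with $R_j$. Integrating in time and using Steps 1 and 2 proves the proposition.
\end{proof}

\subsection{An almost conserved momentum}
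Proposition \ref{trilinear} loses too much when the frequencies are far apart. In that regime we correct the frequency variable instead. To cover timelike geodesics as well, we add a mass parameter. For $\zeta=(\xi,\xi_4)\in\RR^4$, let
\[
p(G,\zeta)=X\cdot\xi+N(g^{ij}\xi_i\xi_j+\xi_4^2)^{1/2},\qquad p^\mu=p(w_{\le\mu},\zeta),\qquad\mathbf L^\mu=\pr_t-\{p^\mu,\cdot\}.
\]
Fix $\nu$, and let $\theta_\mu=\mu^{-1/8}$. For functions homogeneous in $\zeta$, we use the algebra norm
\[
\sn f:=\sum_{|i|+|j|\le J}\frac{\nu^{-|i|}\theta_\nu^{|j|}}{i!\,j!}\sup_{x,\,|\zeta|=1}|\pr_x^i\pr_\zeta^jf|,
\]
where $J$ is a large fixed integer.

\begin{prop}\label{momentum}
There is a function $\Xi(t,x,\zeta)\in\RR^3$, homogeneous of degree one in $\zeta$, such that, uniformly in $\nu$,
\[
\sum_{j\le2}\sn{\pr_\zeta^j(\Xi-\xi)}\les\ep,\qquad\sn{\pr_{t,x}\Xi}\les B\nu^{1-\si}\log2\nu,\qquad\int\sn{\mathbf L^\nu\Xi}\,dt\les\ep .
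\]
\end{prop}
\begin{proof}
\emph{Step 1: one frequency.} Let $2\le\mu\le\nu$, $G=w_{\le\mu}$ and $\theta=\theta_\mu$. We omit factors $\log\mu$. We construct $\Xi_\mu$, homogeneous of degree one, such that on $|\zeta|=1$
\begin{gather}
|\Xi_\mu|\les\min(\ep\mu^{-1/2},B\mu^{-\si}),\qquad|\pr_{t,x}\Xi_\mu|\les B\mu^{1-\si},\label{Xi1}\\
\big\|(\pr_t-\pr_\xi p^\mu\cdot\pr_x)\Xi_\mu+\pr_x(p^\mu-p^{\mu/2})\big\|_{L^1L^\infty}\les\ep\mu^{-0.02}.\label{Xi2}
\end{gather}
Each further derivative will cost $\mu$ if it is in $x$, and $\theta^{-1}$ if it is in $\zeta$.

Up to $O(|\pr b_\mu|+B^2\mu^{1-2\si})$, the function $\pr_x(p^\mu-p^{\mu/2})$ is a smooth multiple of $\pr_xh_\mu(\xi,\xi)$, with indices raised by $g(G)$. Write this as $m(G,\zeta,D)U_\mu$, where $m(G,\zeta,\xi')$ is supported in $|\xi'|\simeq\mu$. Let $\gamma$ and $\vt$ be the cosine and the sine of the angle between $\zeta$ and $(\xi',0)$, for the metric $g(G)\oplus1$. Then $m\Pi=O(\vt^2)$, and $m(1-\Pi)$ is a smooth multiple of the symbol of $\CC$. On the range of the eigenprojections $\Pi^\pm$ of $\cA(G,\xi')$,
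\[
\cA+i(X-\pr_\xi p^\mu)\cdot\xi'=i\vr(\xi')(\pm1-\gamma),\qquad(\pm1-\gamma)(\pm1+\gamma)=\vt^2 .
\]
We therefore set
\[
\Xi_\mu=\re\,\mathfrak n(G,\zeta,D)U_\mu,\qquad\mathfrak n=-\sum_\pm\frac{\pm1+\gamma}{i\vr(\xi')}\,\frac{m\Pi\,\Pi^\pm}{\vt^2+\theta^2}.
\]
For fixed $\zeta$, decompose dyadically in $\vt+\theta$, as in Step 1 of Proposition \ref{trilinear}. The kernels of $m\Pi/(\vt^2+\theta^2)$ and of $\mu\mathfrak n$ have $L^1$ norm $O(\log\mu)$ and first moment $O((\mu\theta)^{-1})$. Derivatives in $G$ cost nothing and derivatives in $\zeta$ cost $\theta^{-1}$. This gives \eqref{Xi1}.

The expression in \eqref{Xi2} contains three further kinds of terms. Derivatives of $G$, and commutators of $\mathfrak n$ with the coefficients of $\LL$, are $O(\theta^{-1}B^2\mu^{1-2\si})$. The terms with $\LL U_\mu$ and $\CC U_\mu$ are $O(\ep\mu^{1/2-\si})$ in $L^1L^\infty$, by \eqref{W3}. The remainder $\theta^2m\Pi/(\vt^2+\theta^2)$ contributes $O(\theta^2B\mu^{1-\si})=O(B\mu^{-0.02})$. This proves \eqref{Xi2}.

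\emph{Step 2: composition.} Let $\Psi_\mu(\zeta)=(\xi+\Xi_\mu,\xi_4)$, and define
\[
\Xi^1=\xi,\qquad\Xi^\mu=\Xi^{\mu/2}\circ\Psi_\mu,\qquad\Xi=\Xi^\nu .
\]
In the variables $(\nu x,\zeta/\theta_\nu)$, all derivatives of positive order of $\Psi_\mu-\mathrm{id}$ are $O(\ep\mu^{-1/4})$. Hence $\sn{f\circ\Psi_\mu}\le(1+C\ep\mu^{-1/4})\sn f$, and the product of these factors is bounded. Also $\sum_\mu\sn{\pr_\zeta^j\Xi_\mu}\les\ep$ for $j\le2$. The chain rule now gives the first two assertions, for every $\Xi^\mu$ with $\mu$ in place of $\nu$ on the right.

For the third, write $p'=p^{\mu/2}$, $\Xi'=\Xi^{\mu/2}$ and $\Psi=\Psi_\mu$, and let $E$ be the expression in \eqref{Xi2}. The chain rule gives
\begin{align*}
\mathbf L^\mu\Xi^\mu-(\mathbf L^{\mu/2}\Xi')\circ\Psi={}&\big(E+\pr_xp'-(\pr_xp')\circ\Psi+\pr_xp^\mu\cdot\pr_\xi\Xi_\mu\big)\cdot(\pr_\xi\Xi')\circ\Psi\\
&-\big(\pr_\xi p^\mu-(\pr_\xi p')\circ\Psi\big)\cdot(\pr_x\Xi')\circ\Psi .
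\end{align*}
All terms other than that of $E$ are $O(B^2\mu^{1-2\si}\theta_\mu^{-1}\log^2\mu)$. We integrate in time and sum over $\mu$, starting from $\mathbf L^1\xi=O(B)$.
\end{proof}

\subsection{Transport of the energy}
Let $\la$ be large, and let $\wt P$ be a smooth multiplier supported in $|\xi|\simeq\la$ and equal to $1$ on $\la/16\le|\xi|\le16\la$. We write $\omega=\xi/|\xi|$ and $f=\pi+i|D|h$.

\begin{prop}\label{transport}
Let $q_0(t,x,\xi)$ be real and supported in $\la/2\le|\xi|\le2\la$, with bounded derivatives in $(t,x,\xi/\la)$. Then
\[
\bigg|\Big[\jp{\Op(q_0)\wt Pf,\wt Pf}\Big]_{t_1}^{t_2}-\int_{t_1}^{t_2}\jp{\Op(\pr_tq_0-\omega\cdot\pr_xq_0)\wt Pf,\wt Pf}\,dt\bigg|\les d_\la^2+(\ep+\la^{-0.1})c_\la^2 .
\]
Here $d_\la$ may be replaced by $(\ep+e^{-t_1\la/4})c_\la$.
\end{prop}
\begin{proof}
Let $\nu\simeq\la^{4/5}$ and $G=w_{\le\nu}$. The choice of $\si$ and $\nu$ ensures
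\begin{equation}\label{numbers}
\la^{-1}\nu^{2-\si}+\la\nu^{-\si-1/2}+\la\nu^{-5\si/3}+\la^2\nu^{-1-2\si}\les\la^{-0.016}.
\end{equation}
Coefficients are evaluated at $G$ unless stated otherwise. We take $\xi_4=0$ in Proposition \ref{momentum} and set
\[
q:=|\Xi|\,q_0(t,x,\Xi),\qquad\psi:=\wt Ph,\qquad\psi':=\wt P\pi .
\]
Since $\la\theta_\nu\ge\nu$, the calculus \eqref{weyl} applies to $q$ and to functions of $G$. These operators move frequencies by at most $\la/100$, up to errors $O(\la^{-100})$, which we ignore. The equations will be tested only against frequencies in $[\la/8,8\la]$, so commutators of $\wt P$ with functions of $G$ play no role. We call a term \emph{acceptable} if it is $O(\ep c_\la)$ in $L^1L^2$.

\emph{Step 1: the equation at frequency $\la$.} Let $\NN[\cdot,\cdot]$ be the symmetric bilinear form of \eqref{N}, and let $A'$ be the derivative of $A$ with respect to $h$. We collect the interactions between frequencies above $\nu$ in
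\[
\TT:=\wt P\sum_{\mu,\mu'>\nu}\Big(\pr_a\big((A'h_\mu)^{ac}\pr_ch_{\mu'}\big)+\NN[V_\mu,V_{\mu'}]\Big),\qquad\|\TT\|_2\les B\la\nu^{-\si}c_\la .
\]
We claim that $\la(\pr_0\psi-\psi')$ is acceptable and that, up to acceptable terms,
\begin{equation}\label{para}
\pr_0\psi'-A^{ac}\pr_a\pr_c\psi=2\NN[V_{\le\nu},\wt PV]+\prs\wt PY+\TT .
\end{equation}
Indeed, the other terms obtained by applying $\wt P$ to $\pr_0h=\pi$ and to \eqref{wave} are the following.
\begin{itemize}
\item The term $O(\Db\,V)$. We use $\Db\in L^1L^\infty$ when $V$ has frequency $\gtrsim\la$. Otherwise \eqref{Y} gives the bound $\ep\la^{1/2-\si}c_\la$.
\item Terms $\la\wt P(EV)$ with $E=X(w)-X(G)$ or $E=F(G)b_{>\nu}$. By \eqref{Y}, $\|E\|_{L^1L^\infty}\les\ep\nu^{-\si-1/2}$, and the part of $E$ at frequency $\simeq\la$ is $O(\la^{-3/2}c_\la)$ in $L^2L^2$. We conclude by \eqref{numbers}.
\item The same terms with $E$ the second order Taylor remainder of $A(w)$ at $G$. Here $\|E\|_\infty\les B^2\nu^{-2\si}$. By \eqref{P2}, the part of $E$ at frequency $\simeq\la$ is $O(B\nu^{-\si}\la^{-1}c_\la)$ in $L^2$.
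\item The change of the coefficients of $\NN$ from $w$ to $G$, which is $O(B^2\nu^{-\si}\la^{1-\si}c_\la)$ in $L^2$.
\item Terms $\pr^2G\cdot\psi$ and $\pr G\cdot\pr G\cdot\psi$, which are acceptable by \eqref{W4} and \eqref{numbers}.
\item Products of $\pr G$ and $\pr\psi$ in which one factor is a divergence or is $\pr b_{\le\nu}$. These are acceptable by \eqref{W2} and \eqref{W4}.
\end{itemize}
The last item also removes the last term of \eqref{N} from $\NN[V_{\le\nu},\wt PV]$. Moreover $\pi_{\le\nu}=\pr_0g+O(B^2\nu^{1-2\si})$.

Write $2\Gamma_{iac}(G)=\pr_ag_{ic}+(K_a)_{ic}$, where $K_a$ is skew. Let $\operatorname{sym}$ denote the symmetric part of a matrix. By \eqref{N}, up to acceptable terms,
\[
2\NN[V_{\le\nu},\wt PV]=2\operatorname{sym}\big(\pr_0g\,g^{-1}\psi'-A^{ac}(\pr_ag-K_a)g^{-1}\pr_c\psi\big)+\prs O(\pr G\,\psi).
\]
These first order terms are those of $D_0^2-A^{ac}D_aD_c$, moved to the right side, where
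\[
D_0\psi=\pr_0\psi-\operatorname{sym}(\pr_0g\,g^{-1}\psi),\qquad D_a\psi=\pr_a\psi-\operatorname{sym}\big((\pr_ag-K_a)g^{-1}\psi\big).
\]
This connection preserves $|\psi|_g^2$. Put $\mathcal S\psi=g^{-1/2}\psi g^{-1/2}$. Conjugation by $\mathcal S$ turns the connection into $\pr+\Om$, with real skew matrices $\Om=O(\pr G)$. Let
\[
\Psi=\mathcal S\psi,\qquad\Psi'=\mathcal S\big(\psi'-\operatorname{sym}(\pr_0g\,g^{-1}\psi)\big).
\]
Then $\la(D_t\Psi-\Psi')$ is acceptable and, up to acceptable terms,
\begin{equation}\label{system}
D_t\Psi'+H\Psi=\mathcal S(\prs Y'+\TT),\qquad\|Y'\|_{L^2L^2}\les\la^{-1/2}d_\la .
\end{equation}
Here $D_t=\pr_0-\frac12\pr_iX^i+\Om_0$ differs from $\pr_t$ by a skew-adjoint operator, and $H=-(\pr_a+\Om_a)A^{ac}(\pr_c+\Om_c)$ is self-adjoint.

\emph{Step 2: the energy identity.} For a symbol $a$, write $\dot a=\pr_ta-\{X\cdot\xi,a\}$. Put
\[
a=\frac q\vr,\qquad a'=\frac{a\dot\vr-\{\vr,q\}}\vr,\qquad\mathfrak e=\mathbf L^\nu q=\dot q-\{\vr,q\}.
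\]
Identifying symbols with their quantizations, we define
\[
E=\jp{a\Psi',\Psi'}+\re\jp{a\Psi,H\Psi}+2\re\jp{iq\Psi,\Psi'}+\re\jp{a'\Psi,\Psi'} .
\]
We differentiate using \eqref{system} and \eqref{weyl}. Apart from the sources and the remainders, $dE/dt$ is the real part of
\begin{multline*}
\jp{(\dot a+a')\Psi',\Psi'}+\jp{(2i\dot q-i\{\vr^2,a\})\Psi,\Psi'}+\jp{(\dot a\vr^2+2a\vr\dot\vr-a'\vr^2-\{\vr^2,q\})\Psi,\Psi}\\
=\jp{(\mathfrak e/\vr)\Psi',\Psi'}+\jp{2i\mathfrak e\Psi,\Psi'}+\jp{(\vr\mathfrak e)\Psi,\Psi}.
\end{multline*}
Since the symbols are scalar, the matrices $\Om$ enter only the remainders. Each remainder, including the term with $\dot a'$, has a factor $\la^{-1}$ and two derivatives in $(t,x)$, distributed among $G$ and $q$. At most two derivatives in $\xi$ fall on $q$. By Proposition \ref{momentum}, \eqref{W4} and \eqref{numbers}, the remainders are
\[
\les\la^{-1}\nu(1+B\nu^{1-\si}\log\nu)c_\la^2\les(\la^{-0.2}+B)c_\la^2 .
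\]
By Proposition \ref{momentum} again, $a=q_0+O(\ep)$, and $\mathfrak e/\vr=\pr_tq_0-\omega\cdot\pr_xq_0$ up to $O(\ep)$ in $L^1_t$. Also $a'/\la=O(\la^{-0.2})$. So $E$ and the integral of the displayed expression agree with the two terms in the proposition, up to the allowed error.

It remains to bound the sources. Acceptable terms contribute $O(\ep c_\la^2)$. Let $U=(\la\psi,\psi')$ and
\[
U_*:=\la^{-1}\wt P\Op(a\cA+iq)U .
\]
The first entry $U_*^1$ differs from $\mathcal S^{-1}(a\Psi'+iq\Psi+\frac12a'\Psi)$ by $O(\la^{-1}(1+B\nu^{1-\si}\log\nu)c_\la)$ in $L^2$. The product of this with $\|\prs Y'+\TT\|_2$ is an allowed error. So we need only estimate
\begin{equation}\label{source}
\iint g\big(\prs Y'+\TT,\overline{U_*^1}\big)\,dx\,dt .
\end{equation}
The symbol $a\cA+iq$ commutes with the symbols $\cA$ and $\CC$. By \eqref{weyl} and Lemma \ref{waves}, $U_*$ satisfies \eqref{W1} and \eqref{W2} with $\mu=\la$, up to two changes. The term $\prs Y$ occurs in both entries, with $\|Y\|_2\les c_\la$. There are additional errors $O(c_\la)$ in \eqref{W1} and $O(\la^{-1}c_\la)$ in \eqref{W2}. Integrating by parts, we see that $\prs Y'$ contributes $O(d_\la^2+\la^{-0.1}c_\la^2)$ to \eqref{source}.

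\emph{Step 3: the term $\TT$.} We integrate $\pr_a$ by parts. When it falls on $G$, the error is $O(B^2\nu^{1-2\si}c_\la^2)$. Each remaining summand is a multiple of a cubic form in $U_\mu$, $U_{\mu'}$ and $\wt P\,\overline{U_*}$. We apply Proposition \ref{trilinear}.

Suppose first that $\la_1:=\min(\mu,\mu')\le\la$. The other two frequencies are $\simeq\la$, and the multiple is $O(\la/\la_1)$. We take $Y_1=0$. By Lemma \ref{waves}, for $j=2,3$,
\begin{gather*}
n_1\les\min(B\la_1^{1-\si},\ep\la_1^{1/2}),\qquad\|e_1\|_{L^1}\les\ep\la_1\nu^{-\si-1/2},\\
n_j\les c_\la,\qquad\|e_j\|_{L^2}\les(\la^{-1/2}+\la\la_1^{-1}\nu^{-\si})c_\la .
\end{gather*}
Since $\la_1\ge\nu$, the choice $\theta=\nu^{-\si/3}$ gives the bound
\[
\ep c_\la^2\log\la\,\big(\la\nu^{-3/2}+\la\nu^{-5\si/3}+\la\nu^{-\si-1/2}+\la^{1/2}\nu^{-\si}+\la^2\nu^{-1-2\si}\big).
\]
By \eqref{numbers}, the sum over the $O(\log\la)$ pairs $(\mu,\mu')$ is $O(\ep c_\la^2)$.

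Otherwise $\mu\simeq\mu'>\la$, the multiple is $O(1)$, and $U_*$ is the factor of lowest frequency. We estimate it by Bernstein's inequality. Since $c_\mu\les\ep/\mu$ and $c_\mu\les(\la/\mu)^{0.9}c_\la$,
\[
n_1n_2n_3\les\la^{3/2}c_\la c_\mu^2\les\ep\la^{1/2}(\la/\mu)^{1.9}c_\la^2 .
\]
With $\theta=\la^{-0.27}$, Proposition \ref{trilinear} and \eqref{W1}--\eqref{W2} multiply this bound by
\[
\log\la\,\big(\theta^2+\theta^{-1}\la^{-1}\nu^{1-\si}+(\mu/\la)\nu^{-\si}\big)\les\la^{-0.53}\mu/\la .
\]
The sum over $\mu$ is again $O(\ep c_\la^2)$. This completes the proof.
\end{proof}

\subsection{End of the proof of Theorem \ref{M1}}
\emph{Property 1.} Fix a large constant $\la_0$. For $\la\ge\la_0$, apply Proposition \ref{transport} with $q_0$ the square of the symbol of $P_\la$. As $h$ and $\pi$ are real,
\[
\|(\pr_xh_\la,\pi_\la)\|_{L^\infty L^2}^2\les(c_\la^0)^2+(\ep+\la_0^{-0.1})c_\la^2 .
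\]
For $\la<\la_0$, the flat energy inequality, \eqref{P1} and \eqref{Y} bound the same norm by $C(\la_0)d_\la$. The other components of $V$ are controlled by Lemma \ref{lapse} and by $\pr_th=\pi+X\cdot\pr h$. We sum with the weights $\la^{2j}$ and absorb the small terms. This gives
\[
\sum\la^{2j}c_\la^2\les\|V(0)\|_{H^j}^2,\qquad j=1,2 .
\]
The case $j=1$ and Lemma \ref{Bbound} improve \eqref{boot}. The case $j=2$ continues the solution up to $t=1$. Property 1 follows from Sobolev's inequality, with \eqref{redh}--\eqref{redb} for $\pr_t^2\g$.

\emph{Property 3.} Along a causal geodesic, let $-\xi$ be the spatial part of the momentum covector and $\xi_4$ the mass. The derivative along the geodesic with respect to $t$ is $\pr_t-\{p(w,\cdot),\cdot\}$. As $w$ is smooth, $p(w,\cdot)-p^\nu$ decays faster than any power of $\nu$. Letting $\nu\to\infty$ in Proposition \ref{momentum}, we see that $\xi$ changes by $O(\ep\sup|\zeta|)$. Property 3 follows.

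\emph{Property 2.} Let $\Pi_0$ be the flat transverse traceless projection and $\phi=|D|\Pi_0f$. Since $\Pi_0\prs=0$, equation \eqref{wave} gives
\begin{equation}\label{half}
\|\phi\|_2\les\ka,\qquad\big\||D|^{-1}(\pr_t-i|D|)\phi\big\|_2\les\ka^2 .
\end{equation}
Up to $O(\ka^2)$ in $L^2$, the electric and magnetic parts of $\R$ are the linearized Ricci tensor of $h$ and the flat curl of $k$. The linearized constraints hold up to the same error. On their kernel, $h$ is transverse traceless modulo $\prs Y$, and $k$ is transverse traceless modulo a Hessian. Neither of these additions affects the curvature. Hence
\[
\R=W+O(\ka^2)\ \text{ in }L^\infty L^2,\qquad W:=\mathbf W(D)\phi+\overline{\mathbf W(D)\phi}.
\]
Here $\mathbf W(\omega)E$ is a constant multiple of the linearized curvature of the plane wave with polarization $E$ and null direction $l=(1,-\omega)$. For such waves, the bilinear form of $Q$ satisfies
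\begin{equation}\label{typeN}
Q\big[\mathbf WE,\overline{\mathbf WE'}\big]=\mathrm{const}\cdot(E\cdot\overline{E'})\ l\otimes l\otimes l\otimes l .
\end{equation}

Take radial multipliers with $\chi_0^2+\sum_{\la\ge\Lambda}\chi_\la^2=1$, where $\chi_\la$ is supported in $[\la/2,2\la]$. Commuting them with $\pr S$,
\[
\int Q[W]\cdot\pr S=\int Q[\chi_0W]\cdot\pr S+\sum_{\la\ge\Lambda}\int Q[\chi_\la W]\cdot\pr S+O(\ka^2/\Lambda).
\]
By \eqref{half}, $\chi_0W$ is within $O(\Lambda\ka^2)$ of a solution of the flat Bianchi equations. So the first integral on the right is $O(\Lambda\ka^3)$.

By Lemma \ref{waves}, the functions $\chi_\la\phi-|D|\chi_\la f$ and $\la^{-1}(\pr_t-i|D|)\chi_\la\phi$ are $O((\ep+\la^{-1/2})\la c_\la)$ in $L^2L^2$. Consider the part of the $\la$-th integral in which neither factor $\phi$ is conjugated. Replace one factor $\chi_\la\phi$ by $(i|D|)^{-1}\pr_t\chi_\la\phi$, and move this operator to the other factor. The integral comes back with the opposite sign, up to $O((\ep+\la^{-1/2})\la^2c_\la^2)$. So it is of this size.

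By \eqref{typeN}, the mixed part is, up to the same error, a constant times
\[
\la^2\int\jp{\Op(l\cdot\pr q_0)\wt Pf,\wt Pf}\,dt,\qquad q_0=\la^{-2}|\xi|^2\chi_\la^2\,S(l,l,l).
\]
Since $S$ is compactly supported in $0<t<1$, Proposition \ref{transport} bounds this by $(\ep+\la^{-0.1})\la^2c_\la^2$. The total is $O(\ka^2(\Lambda\ka+\Lambda^{-0.1}))$. Choosing $\Lambda\simeq\ka^{-10/11}$ gives \eqref{almost}. Theorem \ref{M1} is proved.

\section{Extension and curvature estimates (Theorems \ref{M2} and \ref{M3})}\label{seccurv}
We return to the notation of Sections \ref{secpre} and \ref{secmain}. Throughout, $\iota$ is $(T,\eta)$--admissible.

\subsection{Local solutions inside the spacetime}
\begin{lem}\label{convex}
Let $\Om_{T'}$ lie at distance at least $Cr_4$ from $\pr\Om_T$. Then $\iota$ embeds $\Om_{T'}$, and causal curves of $\M$ between two points of $\iota(\Om_{T'})$ lift to $\Om_T$.
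\end{lem}
\begin{proof}
By the third condition of admissibility, the preimage of $\Sigma_0$ near $\{t=0\}$ is parametrized by a map which is $O(\eta)$--close to $x\mapsto(0,x)$ in $C^1$. Change coordinates by a diffeomorphism of distortion $O(\eta)$, supported near $t=0$, so that $\iota(0,x)=x$. Take $T''$ halfway between $T'$ and $T$. In $\Om_{T''}\cap\{t>0\}$, the function $\log\tau$ decreases along past directed causal curves at a rate comparable to their speed. So these curves reach $t=0$. Thus $(\Om_{T''},\g)$ is a globally hyperbolic development of a ball of $\Sigma_0$. By uniqueness of isometric immersions, $\iota$ is its canonical embedding into $\M$, and the image of this embedding is causally convex.
\end{proof}

Let $a\in\overline{\Om_T}$ be non-initial, with $t>0$, and let $r'\in\{r_2,r_3\}$. In box coordinates, $\log\tau=\log\tau(a)+y^0+O(|y|^2)$. Hence the slab
\[
D_a^{r'}:=B_a^{r'}\cap\{-r'/50<y^0<-r'/100\}
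\]
lies in $\Om_T$, at distance $\gtrsim r'$ from the boundary.

\begin{lem}\label{evolve}
Assume that the boxes of the net meeting $D_a^{r'}$ carry charts of size at most $\ka\les\eta$. Then there is an embedding $\Phi_a:B_a^{r'/200}\to\M$ which pulls $\g$ back to the restriction of a local solution of size
\[
\les\|\R\|_{L^2(D_a^{r'})}+\ka^2\les\ka .
\]
On each box $B_b\subset\Om_T\cap B_a^{r'/300}$, the map $\Phi_a^{-1}\iota$ is a chart of distortion $O(\eta)$.
\end{lem}
\begin{proof}
By Lemma \ref{transition} and admissibility, the given charts have distortion $O(\eta)$ after composition with Poincar\'e maps. Lemma \ref{joining} gives a chart on the slab satisfying \eqref{improved}. By Fubini's theorem, the same bound holds for the induced data, in $H^2\times H^1$, on some disk of radius $r'/2$ in a time slice of this chart, in the middle third of the slab.

On this disk, $\log\tau$ oscillates by $O(r'^2+\eta)$. By Lemma \ref{convex}, a causal curve joining two of its points has length $O(r'^2+\eta)\ll r'$. It would therefore stay in the slab, where the time coordinate of the chart increases along it. So the disk is acausal.

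We apply Theorem \ref{M1} to the disk. The domain of dependence of its inner half contains $B_a^{r'/200}$, and it embeds in $\M$ by Proposition \ref{embed}. On the inner half of the disk, this embedding agrees with $\iota$ to first order, up to $O(\eta)$. Lemma \ref{transition} propagates the agreement along a chain of boxes to $B_b$.
\end{proof}

\subsection{Proof of Theorem \ref{M2}}
Since $z\cdot\pr\log\tau\gtrsim1$ outside $\Om_{T_0}$ and $|z|_z\les\rho$, there is $c>0$ such that $\Om_{(1+2c)T}$ lies within a small multiple of $r_2$ from $\Om_T$. We may take $c\gg r_3$. It suffices to pass from $T$ to $(1+c)T$, and to repeat this a bounded number of times.

For each $b\in\net\cap\Om_{(1+2c)T}$ we choose an embedding $\Phi_b:B_b\to\M$. If $b\in\Om_T$ has distance at least $r_3$ from the boundary, we take $\iota$. Otherwise, let $a=(t,x)$ be a nearest point of $\pr\Om_T$. We take $\Phi^0_x$ if $a$ is initial, and the map of Lemma \ref{evolve} with $r'=r_2$ if it is not. For neighboring $b$, the maps from which $\Phi_b$ is restricted are both close to $\iota$ on a common box in $\Om_T$. By Lemma \ref{transition}, all transition maps have distortion $O(\eta)$.

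Let $\chi_b$ be a partition of unity subordinate to the boxes $B_b^{r_4/4}$. Define $\iota'(z)$ as the point $P\in\M$, close to the points $\Phi_b(z)$, which solves
\[
\sum_b\chi_b(z)\,\Phi_b^{-1}(P)=z .
\]
By the implicit function theorem, $\iota'$ is well defined and smooth, and each $\Phi_b^{-1}\iota'$ has distortion $O(\eta)$. It equals $\iota$ wherever all the relevant $\Phi_b$ do. We obtain charts of size $O(\eta)$ on slightly smaller boxes, and Lemma \ref{joining} restores their radius. So $\iota'$ is $((1+c)T,C\eta)$--admissible.

\subsection{Proof of Theorem \ref{M3}}
For $a\in\net$ with $B_a\subset\Om_T$, let $\ep_a\le\eta$ be the infimum of the sizes of charts on $B_a$. We show that the finite sum
\[
\mathcal E:=\sum_a\varpi(a)\,\ep_a^2
\]
satisfies $\mathcal E\les\ep_0^2$. By \eqref{weight} and Lemmas \ref{transition} and \ref{joining}, this gives the required charts. It also gives the integral bound, since $\int_{B_a}|\R|_z^2\,dz$ is scale invariant and is $O(\ep_a^2)$.

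Call $a$ \emph{deep} if it is not initial and its distance to $\pr\Om_T$ is at least $cr_2$, for a small absolute constant $c$. Let $\mathcal U$ be the union of the boxes $B_a^{r_3}$ over deep $a$.

\emph{Step 1: the charts are controlled by the curvature.} For initial $a$ we use the charts $(\Phi^0_x)^{-1}\iota$. By \eqref{weight} and \eqref{data}, these points contribute $O(\ep_0^2)$ to $\mathcal E$. For any other $a$, Lemma \ref{evolve} with $r'=r_2$ bounds $\ep_a$ by a sum of boundedly many $\ep_b$, with $b$ nearby and either deep or initial. For deep $a$, the same lemma with $r'=r_3$ gives
\[
\ep_a\les\|\R\|_{L^2(B_a^{r_3})}+\eta\sum_{b\text{ near }a}\ep_b .
\]
Since $\varpi$ varies by bounded factors on boxes, we can absorb the last term. We obtain
\begin{equation}\label{step1}
\mathcal E\les\ep_0^2+\int_{\mathcal U}\varpi|\R|_z^2\,dz .
\end{equation}

\emph{Step 2: the energy inequality on one box.} We work in $t>0$. For a function $f$, let
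\[
\mathcal F[f]:=Q[\R]^{\alpha\beta\gamma\de}\,\pr_\alpha f\,Z_\beta Z_\gamma Z_\de .
\]
Let $\Theta=\chi\,\chi'(\tau)\,\tau^{-\de}$, where $\chi,\chi'\ge0$ have bounded derivatives in box coordinates and equal $1$ on $\mathcal U$. The function $\chi$ vanishes within distance $r_1/4$ of $\{t=0\}$ and equals $1$ beyond distance $r_1/2$. The function $\chi'$ is nonincreasing and vanishes within distance $r_3$ of $\pr\Om_T$. Let $\chi_a$ be a partition of unity subordinate to the boxes $B_a^{r_4/4}$, and let $f=\chi_a\Theta$.

Each box on which $f\ne0$ carries a chart of distortion $O(\eta)$ in which $\g$ is a local solution. This chart comes from $\Phi^0_x$, or from Lemma \ref{evolve} with $r'=r_3$. The sizes $\ka_a$ of these solutions satisfy
\[
\ka_a\les\eta,\qquad\sum\varpi(a)\ka_a^2\les\ep_0^2+\mathcal E .
\]
Regard $f$ and $Z$ as given functions of the coordinates of this chart. Apply \eqref{almost} to $f$ times the mollification of $Z\otimes Z\otimes Z$ at scale $\theta$ in box coordinates. The inequality of Lemma \ref{multiplier} holds for every constant $W$, so it is preserved by mollification. Thus the term in which the derivative falls on $Z\otimes Z\otimes Z$ is nonnegative, and we drop it. In the other term, we remove the mollification and return to the coordinates $z$. Since $Z$ is Lipschitz, $f$ is smooth and $\R$ is a tensor, this gives
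\[
\int\mathcal F[\chi_a\Theta]\,dz\le\big(C\theta+C\eta+C_\theta\,\eta^{1/11}\big)\,\varpi(a)\ka_a^2 .
\]
Here we used $\tau^{-\de}|Z|_z^3/\rho\simeq\varpi$.

\emph{Step 3: summation.} Summing over $a$, we get $\int\mathcal F[\Theta]\,dz\le o(1)(\ep_0^2+\mathcal E)$ as $\eta\to0$. We expand $\mathcal F[\Theta]$ by the Leibniz rule.
\begin{itemize}
\item The term with $d\chi'$ is nonnegative.
\item The term with $d\chi$ is supported in initial boxes. Its integral is $O(\ep_0^2)$ by \eqref{data}.
\item The gradient of $\tau^{-\de}$ is $\de\tau^{-\de}\rho^{-1}n$. The $\m$--traces of $\R$ are $O(\eta|\R|_z)$. By Lemma \ref{multiplier}, $\mathcal F[\tau^{-\de}]\simeq\varpi|\R|_z^2$.
\end{itemize}
The same argument applies in $t<0$. Hence $\int_{\mathcal U}\varpi|\R|_z^2\,dz\les\ep_0^2+o(1)\mathcal E$. With \eqref{step1}, this gives $\mathcal E\les\ep_0^2$ and proves Theorem \ref{M3}.

\section{Construction of the global coordinates (Theorem \ref{M4})}\label{secgauge}

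\subsection{Smoothing an atlas}
\begin{lem}\label{smoothing}
Let $\vp_a$ be charts of small distortion on finitely many boxes of the net. Assume that each transition map $\vp_a\vp_b^{-1}$ is $\ka$--close in $C^1$ to a Poincar\'e map $P_{ab}$. Assume that the same holds in $C^3$ when $a,b$ belong to a subset $\net_0$. Then there are charts $\wt\vp_a$, equal to $\vp_a$ for $a\in\net_0$, with $\|\wt\vp_a-\vp_a\|_{C^1}\les\ka$. On the boxes of radius $r_4/2$, their transition maps are $O(\ka)$--close to $P_{ab}$ in $C^3$. The chart $\wt\vp_a$ and its bounds involve only the charts within distance $Cr_4$ of $a$.
\end{lem}
\begin{proof}
Give $\net_0$ the color $0$. Color the other points by $1,\dots,J$ so that boxes of the same color are disjoint; $J$ is an absolute constant. Choose equally spaced radii $r_4=r^{(0)}>\dots>r^{(J)}=r_4/2$. Suppose that the charts of color less than $j$ have been constructed, and are compatible in $C^3$ on the boxes of radius $r^{(j-1)}$. For such $b$, let $\chi_b$ be a fixed bump function of $\wt\vp_b$, supported in that box and equal to $1$ on the box of radius $r^{(j)}$.

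For $a$ of color $j$, start with $\vp=\vp_a$. For each neighbor $b$ of lower color in turn, replace $\vp$ by
\[
\chi_b\,P_{ab}\wt\vp_b+(1-\chi_b)\vp .
\]
Let $\wt\vp_a$ be the result. Each step changes $\vp$ by $O(\ka)$ in $C^1$. Where some $\chi_b$ equals $1$, the original $\vp_a$ has disappeared. There $\wt\vp_a$ is a convex combination of maps $P_{ac}\wt\vp_c$, with coefficients that are bounded in $C^3$ as functions of $\wt\vp_b$. Since $P_{ac}P_{cb}=P_{ab}+O(\ka)$, it is $O(\ka)$--close to $P_{ab}\wt\vp_b$ in $C^3$. This completes the induction.
\end{proof}

\subsection{Normal coordinates}
Along a ray close to the light cone, the boosts of the boxes are unbounded. The next lemma shows that this does not amplify the errors.

\begin{lem}\label{jacobi}
Let $z$ be normal coordinates of a Lorentzian metric on $\Om_T$. Let $\mathbf e$ be the radially parallel orthonormal coframe, $\boldsymbol\omega$ its connection form, and $\wt\R$ the array of curvature components in this frame. If $|\wt\R(z)|_z\le\ka\jp z^{-\de}\rho^{-2}$ with $\ka\ll1$, then
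\[
|\mathbf e-dz|_z+\rho|\boldsymbol\omega|_z\les\ka .
\]
\end{lem}
\begin{proof}
Fix $z$. For $0<\theta\le1$, a subscript $\theta$ denotes evaluation at $\theta z$. We have
\[
\rho_\theta\gtrsim\theta\rho,\qquad\mathfrak b_\theta\les\mathfrak b,\qquad\rho_\theta\mathfrak b_\theta\gtrsim\theta\rho\mathfrak b .
\]
Since $2z=vL+u\Lb$, a check on each vector of the frame \eqref{frame} shows that, for every vector $Y$,
\begin{equation}\label{wedge}
|\theta z\wedge Y|_{\theta z}\les\rho_\theta\min(1,\theta|z|)\,|Y|_z .
\end{equation}
The point is that for $Y=\mathfrak bL$ and $Y=\mathfrak b^{-1}\Lb$, the bivector $z\wedge Y$ is $O(\rho)L\wedge\Lb$, and $L\wedge\Lb$ is invariant under radial boosts.

The field $\theta\,\mathbf e_\theta Y$ is a Jacobi field along the ray. Up to the sign convention for the curvature, the structure equations give
\[
\mathbf e_{\theta'}Y=Y+\int_0^{\theta'}\Big(1-\frac\theta{\theta'}\Big)\wt\R_\theta(\theta z,\mathbf e_\theta Y)\theta z\,\frac{d\theta}\theta,\qquad
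\boldsymbol\omega(z)Y=\int_0^1\wt\R_\theta(\theta z,\theta\,\mathbf e_\theta Y)\,\frac{d\theta}\theta .
\]
Apply \eqref{wedge} to both pairs of indices. The endomorphism $\wt\R_\theta(\theta z,\cdot)\theta z$ then has $|\cdot|_z$--norm $O(\ka\jp{\theta z}^{-\de}\min(1,\theta|z|))$. The integral of this against $d\theta/\theta$ is $O(\ka)$. Gr\"onwall's inequality gives $|\mathbf e_\theta-I|_z\les\ka$.

For $2$--forms, $|\cdot|_z\les(\mathfrak b/\mathfrak b_\theta)|\cdot|_{\theta z}$. Since $\theta\mathfrak b/(\rho_\theta\mathfrak b_\theta)\les1/\rho$, the second formula gives the bound for $\boldsymbol\omega$.
\end{proof}

\subsection{Proof of Theorem \ref{M4}}
In this proof, implicit constants are independent of $A_0,A_1,A_2$. By Theorem \ref{M2}, we extend $\iota$ to a $(1000\,T,CA_2\ep_0)$--admissible map, without changing it on $\Om_{T/2}$. Theorem \ref{M3} provides new charts on $\Om_{500T}$, of size $O(\ep_0\jp a^{-\de})$.

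\emph{Step 1: the smooth metric.} Let $\net_0=\net\cap\Om_{T/8}$. Take the old charts $\wt\vp_a$ for $a\in\net_0$, and the new charts for the other $a$. The transitions between the old $\wt\vp_a$ are isometries between metrics close to $\m$ in $C^2$, so they are close to Poincar\'e maps in $C^3$. The other transitions are controlled by Lemma \ref{transition} and \eqref{pair}.

Apply Lemma \ref{smoothing}, and take a partition of unity $\chi_a$ built from the resulting charts. The new smooth metric is
\[
\sum_{a\in\net_0}\chi_a\,\wt\g+\sum_{a\notin\net_0}\chi_a\,\wt\vp_a^{\,*}\m .
\]
We again call it $\wt\g$. It is unchanged on $\Om_{T/10}$, and we keep the old pairs of charts for $\tau(a)\le T/16$. For the other $a\in\Om_{100T}$, we obtain pairs of charts on $B_a^{2r_4}$ by the averaging of Lemma \ref{joining}, with the same Poincar\'e maps for both families.

If $\tau(a)\ge T/2$, only new charts enter, so \eqref{pair} holds with a constant $O(1)$. This fixes $A_0$. If $T/16\le\tau(a)\le T/2$, the old charts that enter have $\tau\ge T/32$. So \eqref{pair} holds with a constant $O(A_0)$. This fixes $A_1$.

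\emph{Step 2: its normal coordinates.} In $\Om_{T/10}$ the rays are geodesics of $\wt\g$. The part of a ray between $\Om_{T/10}$ and $\pr\Om_{64T}$ has bounded length. In the charts $\wt\vp_a$, which have distortion $O(A_2\ep_0)$, the Christoffel symbols are $O(A_1\ep_0)$. Hence the exponential map of $\wt\g$ at the origin is defined on $\Om_{64T}$ and moves points by $O(A_2\ep_0)$. The parallel frame stays $O(A_2\ep_0)$--close to the coordinate frame.

By \eqref{pair}, Lemma \ref{jacobi} therefore applies with $\ka=O(A_1\ep_0)$. In particular, the exponential map has distortion $O(A_2\ep_0)$. We replace $\iota$ by $\iota\circ\exp$, and pull back $\wt\g$ and the charts. Nothing changes on $\Om_{T/10}$. Now
\[
|\mathbf e-dz|_z+\rho|\boldsymbol\omega|_z\les A_1\ep_0 .
\]
In the chart $\wt\vp_a$, the components of $\mathbf e$ have derivatives $O(A_1\ep_0)$. So they are $O(A_1\ep_0)$--close to a constant Lorentz matrix. After composition with a Poincar\'e map close to the identity, each new pair of charts has distortion $O(A_1\ep_0)$.

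\emph{Step 3: the position of $\Sigma_0$.} Follow the geodesic $\theta\mapsto\exp(0,\theta x)$ through the embeddings $\Phi^0_{x'}$. By Lemma \ref{transition} and \eqref{pair}, each $\wt\vp_a$ is $O(A_1\ep_0\jp a^{-\de})$--close in $C^1$ to a Poincar\'e image of $(\Phi^0_{x'})^{-1}\iota$. The transitions between the $\Phi^0_{x'}$ have distortion $O(\ep_0\jp{x'}^{-\de})$. The geodesic crosses boundedly many boxes at each dyadic scale, so these errors are summable.

Thus, in the coordinates of the $\Phi^0_{x'}$, the parallel frame is $O(A_1\ep_0)$--close to the coordinate frame. The geodesic is at $(0,\theta x)+O(A_1\ep_0\jp{\theta x})$, and in particular it never leaves these coordinates. Since $|\mathbf e-dz|_z\les A_1\ep_0$, the map $(\Phi^0_x)^{-1}\iota$ agrees with the identity to first order at $(0,x)$, up to $O(A_1\ep_0)$. Lemma \ref{transition} extends this to the initial boxes.

All the new bounds required in $\mathbf H(32T)$ with the constant $A_2$ now hold with a constant $O(A_1)$. This fixes $A_2$ and proves Theorem \ref{M4}.

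\section{Geodesic completeness (Theorem \ref{M5})}\label{seccomp}
Let $\gamma$ be a future inextendible causal geodesic. It eventually lies in $t>0$, where $\tau\to\infty$ along it. By Lemma \ref{evolve} and the definition of $\Phi^0_x$, every box carries a chart of distortion $O(\eta)$ in which $\g$ is a local solution of size $O(\eta)$. Fix a large $\Lambda$, and divide $\gamma$ into arcs on which $\tau$ grows by the factor $\Lambda$. By property 3 of Theorem \ref{M1}, each arc is $O_\Lambda(\eta)$--close to a straight $\m$--causal segment, in position and in relative velocity.

In the region $u\le-\ell$, the differential
\[
d\operatorname{arcsinh}(u/\ell)=\frac{du}{u_*}+\frac{|u|}{u_*}\,d\log\ell
\]
has the form \eqref{dtau}, with coefficients $\simeq1$. So this function grows along $\gamma$ at a rate comparable to that of $\log\tau$. Hence $\gamma$ enters $\{u\ge-\ell\}$ and stays there. In this region $\tau\simeq u_*v_*$.

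Consider a straight causal segment which starts in $\{u\ge-2\ell\}$ and has affine length $\Delta$. Let
\[
\varkappa:=\rho^{-1}|\dot\gamma|_z\simeq\frac{\dot u}{u_*}+\frac{\dot v}{v_*},
\]
and use the indices $1,2$ for its endpoints. Along the segment, $u$ is concave and nondecreasing, and $\dot v\le2\dot t\les v_{*1}\varkappa_1$. On the one hand, $\dot u_2\Delta\le u_2-u_1\les u_{*2}$ and $\dot v_2\Delta\le2v_2$, so that $\varkappa_2\les1/\Delta$. On the other hand, $u_*$ and $v_*$ grow by factors $O(1+\varkappa_1\Delta)$, so that $\tau_2/\tau_1\les(1+\varkappa_1\Delta)^2$. If $\tau_2/\tau_1\simeq\Lambda$, we conclude that $\varkappa_2\les\Lambda^{-1/2}\varkappa_1$.

We choose $\Lambda$ large and then $\eta$ small. Then $\varkappa$ is at least halved on every late arc of $\gamma$. The affine length of an arc is $\gtrsim1/\varkappa_1$, so these lengths tend to infinity. Thus $\gamma$ is future complete. The past direction is symmetric, and Theorem \ref{M5} is proved.

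\begin{thebibliography}{99}
\small
\bibitem{AIT} A. Ai, M. Ifrim and D. Tataru, The time-like minimal surface equation in Minkowski space: low regularity solutions, \emph{Invent. Math.} 235 (2024).
\bibitem{BC} H. Bahouri and J.-Y. Chemin, \'Equations d'ondes quasilin\'eaires et estimations de Strichartz, \emph{Amer. J. Math.} 121 (1999).
\bibitem{Bartnik} R. Bartnik, Phase space for the Einstein equations, \emph{Comm. Anal. Geom.} 13 (2005).
\bibitem{BS} A. Bernal and M. S\'anchez, Further results on the smoothability of Cauchy hypersurfaces and Cauchy time functions, \emph{Lett. Math. Phys.} 77 (2006).
\bibitem{Bieri} L. Bieri, An extension of the stability theorem of the Minkowski space in general relativity, \emph{J. Differential Geom.} 86 (2010).
\bibitem{cb} Y. Choquet-Bruhat, Th\'eor\`eme d'existence pour certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires, \emph{Acta Math.} 88 (1952).
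\bibitem{cbg} Y. Choquet-Bruhat and R. Geroch, Global aspects of the Cauchy problem in general relativity, \emph{Comm. Math. Phys.} 14 (1969).
\bibitem{CK} D. Christodoulou and S. Klainerman, \emph{The Global Nonlinear Stability of the Minkowski Space}, Princeton Math. Series 41, 1993.
\bibitem{CM} M. Costabel and A. McIntosh, On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains, \emph{Math. Z.} 265 (2010).
\bibitem{EL} B. Ettinger and H. Lindblad, A sharp counterexample to local existence of low regularity solutions to Einstein equations in wave coordinates, \emph{Ann. of Math.} 185 (2017).
\bibitem{HV} P. Hintz and A. Vasy, Stability of Minkowski space and polyhomogeneity of the metric, \emph{Ann. PDE} 6 (2020).
\bibitem{HV2} P. Hintz and A. Vasy, Microlocal analysis near null infinity in asymptotically flat spacetimes, arXiv:2302.14613.
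\bibitem{KN} S. Klainerman and F. Nicol\`o, \emph{The Evolution Problem in General Relativity}, Birkh\"auser, 2003.
\bibitem{KR} S. Klainerman and I. Rodnianski, Rough solutions of the Einstein-vacuum equations, \emph{Ann. of Math.} 161 (2005).
\bibitem{KRS} S. Klainerman, I. Rodnianski and J. Szeftel, The bounded $L^2$ curvature conjecture, \emph{Invent. Math.} 202 (2015).
\bibitem{LR} H. Lindblad and I. Rodnianski, The global stability of Minkowski space-time in harmonic gauge, \emph{Ann. of Math.} 171 (2010).
\bibitem{LS} L. Lindblom and B. Szil\'agyi, Improved gauge driver for the generalized harmonic Einstein system, \emph{Phys. Rev. D} 80 (2009).
\bibitem{LOW} J. Luk, S.-J. Oh and C. Warnick, Stability of the Minkowski spacetime in Newman--Unti gauge, arXiv:2606.31090.
\bibitem{MT} Y. Mao and Z. Tao, Localized initial data for Einstein equations, arXiv:2210.09437.
\bibitem{Shatah} J. Shatah, Normal forms and quadratic nonlinear Klein--Gordon equations, \emph{Comm. Pure Appl. Math.} 38 (1985).
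\bibitem{Shen23} D. Shen, Global stability of Minkowski spacetime with minimal decay, arXiv:2310.07483.
\bibitem{Shen24} D. Shen, Exterior stability of Minkowski spacetime with borderline decay, arXiv:2405.00735.
\bibitem{Shen26} D. Shen, Global stability of Minkowski spacetime with borderline decay, arXiv:2611.36865.
\bibitem{SW} D. Shen and J. Wan, Sharp decay and regularity thresholds for Minkowski stability in spherical symmetry, arXiv:2611.34283.
\bibitem{ST} H. Smith and D. Tataru, Sharp local well-posedness results for the nonlinear wave equation, \emph{Ann. of Math.} 162 (2005).
\bibitem{Tataru} D. Tataru, Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III, \emph{J. Amer. Math. Soc.} 15 (2002).
\bibitem{Weinberg} S. Weinberg, Infrared photons and gravitons, \emph{Phys. Rev.} 140 (1965).
\bibitem{Zworski} M. Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Math. 138, AMS, 2012.
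\end{thebibliography}
\end{document}
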